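\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Rem}[Prop]{Remark}

\newcommand{\RBbb}{\mathbb R}
\newcommand{\ZBbb}{\mathbb Z}
\newcommand{\EBbb}{\mathbb E}
\newcommand{\mcg}{\Gamma_{g,n}}
\newcommand{\Bbar}{\overline{B}}
\newcommand{\Min}{\mathop{\rm Min}\nolimits}
\newcommand{\pr}{\mathop{\rm pr}\nolimits}
\newcommand{\CAT}{{\rm CAT}}
\newcommand{\cc}{{\bf c}}

\begin{document}

\title[Classification of CAT(0) Mapping Class Groups]
{Classification of CAT(0) Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which mapping class groups act properly and cocompactly on a $\CAT(0)$ space. Apart from the virtually free ones, only the group of the torus with two marked points does. In particular, the mapping class group of the closed surface of genus two is not $\CAT(0)$. There are two main consequences. The first is that a finite extension of a $\CAT(0)$ group need not be $\CAT(0)$. The second is that the spherical Artin groups of types $D_n$ ($n\geq 4$), $E_6$, $E_7$ and $E_8$ are not $\CAT(0)$. The proofs rest on a rigidity property of the translation lengths of Dehn twists.
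\end{abstract}

\maketitle

\thispagestyle{empty}

\baselineskip=16pt

\section{Introduction}

Much of the theory of mapping class groups is modelled on that of isometry groups of nonpositively curved spaces, and the Weil-Petersson metric comes close to making the comparison exact. Let $\mcg$ be the mapping class group of a closed oriented surface of genus $g$ with $n$ marked points, which may be permuted. The Weil-Petersson completion of Teichm\"uller space is a $\CAT(0)$ space on which $\mcg$ acts with compact quotient, and Daskalopoulos and Wentworth \cite{DW} showed that every mapping class is a semisimple isometry of it. What is missing is properness, since Dehn twists have fixed points. In this paper we decide when some other space can do better.

An isometric action on a proper $\CAT(0)$ space is {\bf geometric} if it is properly discontinuous and cocompact, and a group is {\bf CAT(0)} if it has such an action. For $g\geq 3$, and for $g=2$, $n\geq 2$, the group $\mcg$ has no proper semisimple action at all, by Kapovich and Leeb \cite{KL} (see also \cite[II.7.26]{BH}). In low genus the evidence has pointed the other way. Bridson \cite{Bri} constructed a proper semisimple action of $\Gamma_{2,0}$. The braid groups on at most seven strands are $\CAT(0)$ \cite{Bra,BM,HKS,J}, and therefore $\Gamma_{2,0}$ and the groups $\Gamma_{0,n}$, $n\leq 8$, have $\CAT(0)$ subgroups of finite index. To our knowledge the question has remained open for $\Gamma_{0,n}$ with $n\geq 5$, for $\Gamma_{1,n}$ with $n\geq 3$, and for $\Gamma_{2,0}$ and $\Gamma_{2,1}$. Our main result settles all of these cases.

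\begin{Thm} \label{T:main}
The group $\mcg$ is $\CAT(0)$ if and only if $3g-3+n\leq 1$ or $(g,n)=(1,2)$.
\end{Thm}

\noindent The cases are listed in Table 1. No assumption is made on the dimension or the local structure of the space.

\begin{table}[h]
\centering
\begin{tabular}{|c||c|c|} \hline
$(g,n)$ & $\CAT(0)$ & reason \\ \hline\hline
$3g-3+n\leq 1$ & yes & virtually free \\ \hline
$(1,2)$ & yes & \cite{Bra} \\ \hline
$(0,n)$ with $n\geq 5$, and $(2,0)$ & no & Proposition \ref{P:sphere} \\ \hline
$(1,n)$ with $n\geq 3$, and $(2,1)$ & no & Proposition \ref{P:torus} \\ \hline
$(2,n)$ with $n\geq 2$, and $g\geq 3$ & no & \cite{KL}, or Proposition \ref{P:torus} \\ \hline
\end{tabular}
\bigskip
\caption{\emph{Classification of $\CAT(0)$ Mapping Class Groups.}}
\end{table}

The proof goes as follows. In a geometric action, commuting Dehn twists translate a common flat, and the relations in the group determine the angles between them up to a few parameters. The boundary of the space imposes two kinds of inequality on these angles. Certain cycles of curves give closed local geodesics in the boundary, and these have length at least $2\pi$ (Lemma \ref{L:cycle}). An element of order $k$ with finite centralizer must move each boundary point through an angle of at least $2\pi/k$ (Lemma \ref{L:rotation}). For the four strand braid group modulo its center there is one parameter, and the two inequalities leave exactly one value for it (Proposition \ref{P:four}). In genus zero this value is incompatible with the symmetry among the marked points. On the torus with three marked points it forces a rotation of order three to move a boundary point by less than $2\pi/3$. All other surfaces reduce to these two cases.

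Theorem \ref{T:main} has two consequences outside of surface theory. A subgroup of finite index in a $\CAT(0)$ group is $\CAT(0)$, and whether the converse holds is a long-standing question. We know of no earlier counterexample.

\begin{Thm} \label{T:extension}
The group $\Gamma_{0,5}$ is not $\CAT(0)$, but it has a $\CAT(0)$ subgroup of index five. There is also a torsion free group that is not $\CAT(0)$ but has a $\CAT(0)$ subgroup of finite index. In particular, being $\CAT(0)$ is not a commensurability invariant.
\end{Thm}

The second consequence concerns the problem of which Artin groups are $\CAT(0)$ \cite{Ch}. It was long conjectured that all of them are, and a recent preprint \cite{O} gives a counterexample with $116$ generators. The conjecture already fails for classical groups of spherical type.

\begin{Thm} \label{T:artin}
The Artin groups of types $D_n$ $(n\geq 4)$, $E_6$, $E_7$ and $E_8$ are not $\CAT(0)$.
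\end{Thm}

\noindent Spherical Artin groups with at most three generators are $\CAT(0)$ \cite{Bra}, so among spherical types the rank of $D_4$ is the least possible. The theorem also shows that a Garside group need not be $\CAT(0)$. We do not decide whether all braid groups are $\CAT(0)$. We do show, in Section \ref{S:further}, that in any geometric action of a braid group modulo its center the lengths and angles of Dehn twists are determined up to one scale factor.

\smallskip
\noindent
\emph{Attribution.} The method of evaluating surface relations in the homomorphism that a semisimple isometry defines on its centralizer comes from \cite{KL,BH,Bri}. Lemma \ref{L:cocompact} is essentially due to Ruane \cite{R}, and the circumcenter argument in Lemma \ref{L:rotation} is standard. The closest precursor of Proposition \ref{P:four} is the rigidity theorem of Crisp and Paoluzzi \cite{CP} for actions of the same group on two dimensional spaces. For type $D_4$, Brady and McCammond \cite{BM} observed that one natural complex fails to be $\CAT(0)$. Nothing from \cite{O} is used here.


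\section{Mapping Class Groups and Dehn Twists} \label{S:mcg}

We collect here the facts about surfaces that will be needed. Unless another source is given they can be found in \cite{FM}. Write $\Sigma_{g,n}$ for the surface with its marked points, and $P_{g,n}\subset\mcg$ for the {\bf pure} subgroup, which fixes each marked point. A {\bf curve} is an isotopy class of essential nonperipheral simple closed curves, and $T_c$ is the Dehn twist about $c$. We have $\gamma T_c\gamma^{-1}=T_{\gamma c}$. A product of nonzero powers of twists about distinct disjoint curves determines those curves.

Let $\cc$ be a collection of $k$ distinct disjoint curves. Their twists generate a group $A(\cc)\cong\ZBbb^k$, whose centralizer consists of the classes that fix each curve of $\cc$. The pure classes that also preserve the sides of each curve form a subgroup of finite index in this centralizer. The quotient of this subgroup by $A(\cc)$ is the product of the pure mapping class groups of the components of $\Sigma_{g,n}\setminus\cc$, where the new ends are treated as marked points. We refer to this as {\bf cutting along} $\cc$. The group $P_{0,3}$ is trivial, $P_{0,4}$ is free of rank two, and $P_{0,n}$ is torsion free.

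The braid group $B_n$ is the mapping class group of a disk with marked points $1,\ldots,n$ on a diameter. Let $\sigma_1,\ldots,\sigma_{n-1}$ be the standard half twists. Round curves will be labelled by the points they enclose, as in $c_{23}$ and $c_{123}$. The twist about the round curve enclosing $1,\ldots,j$ is
$$
T_j=(\sigma_1\cdots\sigma_{j-1})^j\ .
$$
The generators of $B_j$ are conjugate to each other, so for every homomorphism $h:B_j\to\RBbb$,
\begin{equation} \label{E:fulltwist}
h(T_i)=i(i-1)\,h(\sigma_1)\ ,\qquad 2\leq i\leq j\ .
\end{equation}
For $n\geq 3$ the center of $B_n$ is generated by $T_n$. Collapsing the boundary of the disk to a marked point $\infty$ identifies $\Bbar_n=B_n/\langle T_n\rangle$ with the stabilizer of $\infty$ in $\Gamma_{0,n+1}$, a subgroup of index $n+1$.

We use three relations.
\begin{enumerate}
\item[(R1)] If $c$ bounds a disk with three marked points, then $T_c=T_{d_1}T_{d_2}T_{d_3}$, where $d_1,d_2,d_3$ are curves in the disk enclosing the three pairs of these points. Any given curve in the disk can be taken to be one of the $d_i$.
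\item[(R2)] If $a$ and $b$ meet once and $s$ is the boundary of a regular neighborhood of $a\cup b$, then $T_s=(T_aT_b)^6$.
\item[(R3)] Suppose $a,b,a'$ form a {\bf chain}: $a$ and $a'$ are disjoint and each meets $b$ once. If $d,d'$ are the boundary curves of a regular neighborhood of the chain, then $T_dT_{d'}=(T_aT_bT_{a'})^4$.
\end{enumerate}
In (R2) and (R3), the twists on the right hand side are conjugate to each other in the group they generate.

The groups $\Gamma_{2,0}$ and $\Gamma_{1,2}$ contain a central hyperelliptic involution $\iota$. In $\Gamma_{1,2}$ it exchanges the two marked points. The Birman-Hilden correspondence gives (see also \cite{L})
\begin{equation} \label{E:hyperelliptic}
\Gamma_{2,0}/\langle\iota\rangle\cong\Gamma_{0,6}\ ,\qquad
P_{1,2}\cong\Gamma_{1,2}/\langle\iota\rangle\cong\Bbar_4\ .
\end{equation}
The second isomorphism can be chosen to take the twists about a given chain of three distinct curves to $\sigma_1,\sigma_2,\sigma_3$.

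Finally, we need two elements of finite order.

\begin{Lem} \label{L:orderthree}
\par\noindent
\begin{enumerate}
\item There is an element $\rho\in\Bbar_4$ of order three with finite centralizer, and a curve $c$ enclosing two of the points $1,\ldots,4$, such that $c$ and $\rho c$ both lie inside a curve enclosing three of them.
\item There is an element $\rho\in P_{1,3}$ of order three with finite centralizer, and a curve $a$ that meets $\rho a$ once.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1), place the four points at $0$ and the cube roots of unity. Let $\rho$ be the rotation by $2\pi/3$, and let $c$ bound a neighborhood of the segment $[0,1]$. For (2), let $\rho$ be the rotation of the hexagonal torus by $2\pi/3$, and mark its three fixed points. Take $a$ to be a shortest closed Euclidean geodesic that avoids the marked points.

In both cases the quotient by $\rho$ is a sphere with three distinguished points, so $\rho$ has exactly one fixed point in Teichm\"uller space. The centralizer of $\rho$ fixes this point and is therefore finite.
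\end{proof}


\section{Translation Lengths and Angles at Infinity} \label{S:cat}

Throughout this section $G$ acts geometrically on a proper $\CAT(0)$ space $X$. Our general reference is \cite{BH}. For $\gamma\in G$, the {\bf translation length} $|\gamma|=\inf_x d(x,\gamma x)$ is attained on a nonempty closed convex set $\Min(\gamma)$. It is positive exactly when $\gamma$ has infinite order. In that case $\gamma$ has axes, and their common forward endpoint is denoted by $\gamma^+\in\partial X$. We write $Z(\cdot)$ and $N(\cdot)$ for centralizers and normalizers in $G$.

\begin{Lem} \label{L:cocompact}
Let $\alpha_1,\ldots,\alpha_k\in G$. Their common centralizer acts cocompactly on $\bigcap_i\Min(\alpha_i)$.
\end{Lem}

\begin{proof}
Let $K$ be a compact set with $GK=X$, and suppose that $\gamma K$ meets the intersection. Then each $\gamma^{-1}\alpha_i\gamma$ moves a point of $K$ a distance $|\alpha_i|$. By properness there are finitely many possibilities for the $k$-tuple $(\gamma^{-1}\alpha_i\gamma)$. Two elements $\gamma$ giving the same $k$-tuple lie in the same right coset of the centralizer.
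\end{proof}

Let $A\subset G$ be isomorphic to $\ZBbb^k$. By the Flat Torus Theorem \cite[II.7.1]{BH}, the set $\Min(A)=\bigcap_{\alpha\in A}\Min(\alpha)$ is nonempty and splits as $Y_A\times\EBbb^k$. The group $A$ acts trivially on $Y_A$ and as a lattice of translations on $\EBbb^k$. The normalizer $N(A)$ preserves $\Min(A)$ and its splitting, and $Z(A)$ acts on the factor $\EBbb^k$ by translations.

\begin{Lem} \label{L:inherit}
\par\noindent
\begin{enumerate}
\item If $Z(A)\subset N\subset N(A)$, then $N/A$ acts geometrically on $Y_A$.
\item Subgroups of finite index in $\CAT(0)$ groups are $\CAT(0)$.
\item If $F$ is a finite normal subgroup of a group $H$, then $H$ is $\CAT(0)$ if and only if $H/F$ is.
\end{enumerate}
\end{Lem}

\begin{proof}
The action in (1) is cocompact by Lemma \ref{L:cocompact}. If $\gamma\in N$ moves $y\in Y_A$ a distance at most $R$, then some element of $\gamma A$ moves $(y,0)$ a distance at most $R+{\rm diam}(\EBbb^k/A)$. Hence the action is proper. Part (2) is clear. In (3), an action of $H/F$ is also an action of $H$. Conversely, if $H$ acts geometrically, then $H/F$ acts geometrically on the fixed set of $F$, which is nonempty, closed and convex.
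\end{proof}

Suppose $\gamma$ has infinite order, and orient the line factor of $\Min(\gamma)=Y_{\langle\gamma\rangle}\times\RBbb$ towards $\gamma^+$. An element $\delta\in Z(\gamma)$ translates this factor by a real number $\tau$, and we set
$$
\langle\gamma,\delta\rangle=|\gamma|\,\tau\ .
$$
We also put $\langle 1,\delta\rangle=0$. This pairing is defined only for commuting elements. It is invariant under simultaneous conjugation, and
\begin{equation} \label{E:homomorphism}
\langle\gamma,\,\cdot\,\rangle: Z(\gamma)\longrightarrow\RBbb\quad\text{is a homomorphism.}
\end{equation}
On a subgroup $A\cong\ZBbb^k$ it is the Euclidean inner product of translation vectors in $\EBbb^k$. In particular it is symmetric and positive definite there, with $\langle\gamma,\gamma\rangle=|\gamma|^2$.

For $\gamma\in Z(A)$, let $\bar\gamma$ be the induced isometry of $Y_A$, and let $\pr_A\gamma\in A\otimes\RBbb$ be the vector by which $\gamma$ translates $\EBbb^k$. This vector is determined by the equations $\langle\alpha,\pr_A\gamma\rangle=\langle\alpha,\gamma\rangle$, $\alpha\in A$. The translation length of $\gamma$ can be computed in the invariant closed convex set $Y_A\times\EBbb^k$, so
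\begin{equation} \label{E:pythagoras}
|\bar\gamma|^2=|\gamma|^2-|\pr_A\gamma|^2\ .
\end{equation}

With the angular metric $\angle$, the boundary $\partial X$ is a complete $\CAT(1)$ space \cite[II.9.13]{BH}. The boundary of a flat in $X$ is an isometrically embedded round sphere. Thus, if $\gamma$ and $\delta$ generate $\ZBbb^2$, then $\gamma^+$ and $\delta^+$ are joined by a unique geodesic. Its length lies in $(0,\pi)$ and is given by
\begin{equation} \label{E:angle}
\cos\angle(\gamma^+,\delta^+)=\frac{\langle\gamma,\delta\rangle}{|\gamma|\,|\delta|}\ .
\end{equation}
The next two lemmas give lower bounds for such angles. Both depend on cocompactness.

\begin{Lem} \label{L:rotation}
Suppose $\rho\in G$ has order $k\geq 2$ and finite centralizer. Then $\angle(\xi,\rho\xi)\geq 2\pi/k$ for every $\xi\in\partial X$.
\end{Lem}

\begin{proof}
Suppose not. Joining each $\rho^i\xi$ to $\rho^{i+1}\xi$ by a geodesic gives a loop of length $L<2\pi$. Choose points $p,q$ that divide it into two arcs of length $L/2$, and let $m$ be the midpoint of the geodesic from $p$ to $q$. For $\eta$ on the loop, put $u=\angle(p,\eta)$, $v=\angle(q,\eta)$ and $w=\angle(p,q)$. Then $u+v\leq L/2$ and $|u-v|\leq w\leq L/2$. Comparison with a spherical triangle gives
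$$
\cos\angle(m,\eta)\geq\frac{\cos u+\cos v}{2\cos(w/2)}
=\frac{\cos\frac{u+v}{2}\,\cos\frac{u-v}{2}}{\cos(w/2)}\geq\cos(L/4)\ .
$$
So the orbit of $\xi$ has radius less than $\pi/2$. It therefore has a unique circumcenter $\zeta\in\partial X$ \cite[II.2.7]{BH}, and $\rho$ fixes $\zeta$. The ray from a point of $\Min(\rho)$ to $\zeta$ is then fixed pointwise by $\rho$. But $\Min(\rho)$ is compact, by Lemma \ref{L:cocompact}.
\end{proof}

\begin{Lem} \label{L:cycle}
Let $\gamma_1,\ldots,\gamma_m\in G$, with indices taken modulo $m$. Suppose that for each $i$:
\begin{enumerate}
\item $\gamma_i$ and $\gamma_{i+1}$ generate a subgroup isomorphic to $\ZBbb^2$;
\item the group $Z(\gamma_i)/\langle\gamma_i\rangle$ is word hyperbolic, and in it no nonzero power of $\gamma_{i-1}$ equals a power of $\gamma_{i+1}$.
\end{enumerate}
Then $\sum_i\angle(\gamma_i^+,\gamma_{i+1}^+)\geq 2\pi$.
\end{Lem}

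\begin{proof}
Join consecutive points $\gamma_i^+$ by geodesics. We claim that the resulting loop is a local geodesic.

Fix $i$ and write $\Min(\gamma_i)=Y\times\RBbb$. By Lemma \ref{L:inherit}, a word hyperbolic group acts geometrically on $Y$, so $Y$ is Gromov hyperbolic. The isometries $\bar\gamma_{i-1}$ and $\bar\gamma_{i+1}$ of $Y$ have infinite order. Their attracting points are distinct, because two elements of infinite order in a hyperbolic group that share a fixed point at infinity have a common nontrivial power. Hence there is a geodesic line $\ell\subset Y$ joining these two points \cite[III.H.3.2]{BH}.

The boundary of the flat $\ell\times\RBbb$ is an isometrically embedded circle in $\partial X$. It consists of two semicircles issuing from $\gamma_i^+$, one through each end of $\ell$. An axis of $\gamma_{i\pm1}$ in $Y\times\RBbb$ projects to an axis of $\bar\gamma_{i\pm 1}$. So $\gamma_{i-1}^+$ is interior to one semicircle and $\gamma_{i+1}^+$ is interior to the other. Near $\gamma_i^+$ the loop therefore runs along the circle without turning back, and the claim follows.

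In a $\CAT(1)$ space, local geodesics of length less than $\pi$ are geodesics, and they are determined by their endpoints \cite[II.1.4]{BH}. If the loop had length less than $2\pi$, its two halves would be distinct geodesics of this kind with the same endpoints.
\end{proof}

\begin{Rem} \label{R:five}
Lemma \ref{L:rotation} alone already shows that $\Gamma_{0,5}$ is not $\CAT(0)$. Let $c,c'$ be distinct disjoint curves on $\Sigma_{0,5}$. Then $c'$ lies in the disk with three marked points bounded by $c$. By \eqref{E:fulltwist} and \eqref{E:homomorphism}, $\langle T_c,T_{c'}\rangle=|T_c|^2/3$. All twists are conjugate, so $\angle(T_c^+,T_{c'}^+)=\arccos(1/3)$, which is less than $2\pi/5$. Now place the marked points at the fifth roots of unity. The rotation by $4\pi/5$ has finite centralizer, as in Lemma \ref{L:orderthree}, and it takes the curve around two adjacent points to a disjoint curve.
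\end{Rem}


\section{Rigidity of the Four Strand Braid Group} \label{S:four}

The key step is the following.

\begin{Prop} \label{P:four}
In every geometric action of $\Bbar_4$ on a $\CAT(0)$ space, $|T_3|=\frac32|T_2|$.
\end{Prop}

\begin{proof}
Call a curve on $\Sigma_{0,5}$ {\bf small} or {\bf large} according to whether the side not containing $\infty$ has two or three marked points. Twists about small curves are conjugate to $T_2$, and twists about large curves are conjugate to $T_3$. Put $r=|T_3|/|T_2|$.

Suppose a small curve $c$ lies inside a large curve $c'$. Apply \eqref{E:fulltwist} to the homomorphism $\langle T_{c'},\cdot\,\rangle$ on the braid group of the disk bounded by $c'$. This gives
\begin{equation} \label{E:nested}
\langle T_{c'},T_c\rangle=\tfrac13|T_3|^2\ .
\end{equation}
Next apply (R1) to the disk bounded by $c_{12}$ that contains $3,4,\infty$. It expresses $T_{c_{12}}$ as a product of $T_{c_{34}}$ and two twists about large curves enclosing $c_{12}$. Pairing with $T_{c_{12}}$ and using \eqref{E:nested},
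$$
\langle T_{c_{12}},T_{c_{34}}\rangle=|T_2|^2-\tfrac23|T_3|^2\ .
$$
Let $\theta=\angle(T_c^+,T_{c'}^+)$ for a nested pair as above, and let $\theta'=\angle(T_{c_{12}}^+,T_{c_{34}}^+)$. By \eqref{E:angle}, $\cos\theta=r/3$ and $\cos\theta'=1-2r^2/3$. Since $\theta'<\pi$ we have $r<\sqrt3$, and
\begin{equation} \label{E:thetas}
\theta=\frac{\pi}{2}-\arcsin\frac r3\ ,\qquad \theta'=2\arcsin\frac{r}{\sqrt3}\ .
\end{equation}

For the lower bound on $r$, consider the five curves
$$
c_{12}\ ,\ c_{123}\ ,\ c_{23}\ ,\ c_{234}\ ,\ c_{34}
$$
in cyclic order. Consecutive curves are disjoint. Four of the consecutive pairs are nested, and the fifth is $c_{34},c_{12}$. Cutting along any curve $c$ shows that $Z(T_c)/\langle T_c\rangle$ contains the free group $P_{0,4}$ with finite index. The two neighbors $b,b'$ of $c$ in the cycle are distinct, so there is no relation $T_b^p=T_{b'}^qT_c^l$ with $p\neq0$. Hence Lemma \ref{L:cycle} applies to the five twists, and $4\theta+\theta'\geq2\pi$. By \eqref{E:thetas} this says
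$$
\arcsin\frac r{\sqrt3}\geq 2\arcsin\frac r3\ .
$$
Both sides lie in $(0,\pi/2)$. Taking sines gives $\sqrt3/2\geq\sqrt{1-r^2/9}$, that is, $r\geq3/2$.

For the upper bound, take $\rho$ and $c$ as in Lemma \ref{L:orderthree} (1). The curves $c$ and $\rho c$ lie inside a common large curve. By Lemma \ref{L:rotation} and the triangle inequality,
$$
2\pi/3\leq\angle(T_c^+,T_{\rho c}^+)\leq2\theta\ .
$$
Thus $r=3\cos\theta\leq 3/2$.
\end{proof}

For more strands this becomes a linear relation.

\begin{Cor} \label{C:linear}
Suppose $\Bbar_n$, $n\geq4$, acts geometrically on a $\CAT(0)$ space, and put $\alpha_j=\langle T_j,\sigma_1\rangle$ for $2\leq j\leq n$. Then
\begin{equation} \label{E:linear}
6\alpha_2-8\alpha_3+3\alpha_4=0\ .
\end{equation}
\end{Cor}

\begin{proof}
Note that $T_n=1$ and $\alpha_n=0$. By \eqref{E:fulltwist},
\begin{equation} \label{E:alpha}
\langle T_j,T_i\rangle=i(i-1)\alpha_j\ ,\qquad 2\leq i\leq j\leq n\ .
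\end{equation}
Let $A$ be generated by $T_4,\ldots,T_{n-1}$; it is trivial if $n=4$. Cutting along the corresponding curves leaves one copy of $\Sigma_{0,5}$ and some copies of $\Sigma_{0,3}$. So the image of $B_4$ in $Z(A)/A$ is a copy of $\Bbar_4$ of finite index. By Lemma \ref{L:inherit} it acts geometrically on $Y_A$.

By \eqref{E:alpha}, $\pr_AT_2=\frac16T_4$, $\pr_AT_3=\frac12T_4$ and $|T_4|^2=12\alpha_4$. Then \eqref{E:pythagoras} gives
$$
|\overline T_2|^2=2\alpha_2-\tfrac13\alpha_4\ ,\qquad
|\overline T_3|^2=6\alpha_3-3\alpha_4\ .
$$
By Proposition \ref{P:four}, $4|\overline T_3|^2=9|\overline T_2|^2$, and this is \eqref{E:linear}.
\end{proof}

\noindent Every polynomial $Q$ of degree at most two satisfies
\begin{equation} \label{E:quadratic}
6Q(2)-8Q(3)+3Q(4)=Q(0)\ .
\end{equation}
So if $\alpha_j=Q(j)$ for such a polynomial, the corollary says that $Q(0)=0$.


\section{Proof of Theorem \ref{T:main}} \label{S:proof}

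We treat the sphere and the torus in turn.

\begin{Prop} \label{P:sphere}
For $n\geq5$, the group $\Gamma_{0,n}$ is not $\CAT(0)$.
\end{Prop}

\begin{proof}
Suppose $\Gamma_{0,n}$ acts geometrically. Label the marked points $1,\ldots,n$ along a great circle, with half twists $\sigma_1,\ldots,\sigma_{n-1}$. The stabilizer of the last point is $\Bbar_{n-1}$, and it also acts geometrically. Hence the numbers $\alpha_j=\langle T_j,\sigma_1\rangle$, $2\leq j\leq n-1$, satisfy \eqref{E:linear}.

The curve enclosing $1,\ldots,j$ also bounds a disk containing the other $n-j$ points. Therefore
$$
T_j=(\sigma_{j+1}\cdots\sigma_{n-1})^{n-j}\ ,
$$
a product of $(n-j)(n-j-1)$ half twists. The elements $\sigma_3,\ldots,\sigma_{n-1}$ commute with $T_2$ and are conjugate in the group they generate. So $\langle T_2,\sigma_l\rangle$ has the same value $\beta$ for all $l\geq3$. By \eqref{E:alpha} and the symmetry of the pairing,
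$$
2\alpha_j=\langle T_j,T_2\rangle=\langle T_2,T_j\rangle=\beta\,(n-j)(n-j-1)\ .
$$
The case $j=2$ shows that $\beta>0$. On the other hand, \eqref{E:linear} and \eqref{E:quadratic} give $\beta\,n(n-1)=0$. This is a contradiction.
\end{proof}

\begin{Prop} \label{P:torus}
The group $P_{1,3}$ is not $\CAT(0)$.
\end{Prop}

\begin{proof}
Suppose $P_{1,3}$ acts geometrically. Take $\rho$ and $a$ as in Lemma \ref{L:orderthree} (2), and put $b=\rho a$. Let $s$ be the boundary of a regular neighborhood of $a\cup b$. It bounds a disk containing the three marked points $p_1,p_2,p_3$. By (R1), $T_s=T_{d_1}T_{d_2}T_{d_3}$, where $d_i$ lies in this disk and encloses the two marked points other than $p_i$. All of these twists commute with $T_a$ and $T_b$.

Rescale the metric so that $|T_a|=|T_b|=1$, and put
$$
x=\langle T_a,T_s\rangle\ ,\qquad y_i=\langle T_a,T_{d_i}\rangle\ .
$$
Pairing $T_a$ with (R1), and $T_s$ with (R2), we find
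\begin{equation} \label{E:x}
x=y_1+y_2+y_3\ ,\qquad \langle T_s,T_b\rangle=x\ ,\qquad |T_s|^2=12x\ .
\end{equation}

Now fix $i$. Extend $a,b$ to a chain $a,b,a'$ that is disjoint from $d_i$ and such that $a\cup a'$ separates $p_i$ from $d_i$. One boundary curve of a neighborhood of the chain is $d_i$, and the other encloses only $p_i$. So (R3) reads $T_{d_i}=(T_aT_bT_{a'})^4$. Pairing $T_{d_i}$ with this relation and with (R2) gives
$$
|T_{d_i}|^2=12y_i\ ,\qquad\langle T_{d_i},T_s\rangle=12y_i\ .
$$
Let $A=\langle T_{d_i}\rangle$. These equations show that $\pr_AT_a=\frac1{12}T_{d_i}$ and $\pr_AT_s=T_{d_i}$. By \eqref{E:pythagoras}, the translation lengths on $Y_A$ satisfy
\begin{equation} \label{E:bars}
|\overline T_a|^2=1-\tfrac1{12}y_i\ ,\qquad|\overline T_s|^2=12x-12y_i\ .
\end{equation}

Cutting along $d_i$ identifies $Z(A)/A$ with $P_{1,2}$, and by \eqref{E:hyperelliptic} this is $\Bbar_4$. Under the identification, $\overline T_a=\sigma_1$ and $\overline T_b=\sigma_2$. Hence $\overline T_a^{\,2}=T_2$ and $\overline T_s=(\sigma_1\sigma_2)^6=T_3^2$. The action on $Y_A$ is geometric, so Proposition \ref{P:four} gives
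$$
|\overline T_s|=2|T_3|=3|T_2|=6|\overline T_a|\ .
$$
Substituting \eqref{E:bars}, we get $12x=36+9y_i$. We sum over $i$ and use \eqref{E:x} to obtain $36x=108+9x$. Thus $x=4$.

By \eqref{E:angle} and \eqref{E:x}, both $T_a^+$ and $T_b^+$ make an angle $\theta$ with $T_s^+$, where
$$
\cos\theta=\frac{x}{\sqrt{12x}}=\frac1{\sqrt3}>\frac12\ .
$$
Since $T_b^+=\rho\,T_a^+$, it follows that $\angle(T_a^+,\rho\,T_a^+)\leq2\theta<2\pi/3$. This contradicts Lemma \ref{L:rotation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
If $3g-3+n\leq1$, then $\mcg$ is finitely generated and virtually free (possibly finite), so it acts geometrically on a tree. The group $B_4$ is $\CAT(0)$ \cite{Bra}. By Lemma \ref{L:inherit} (1) so is $\Bbar_4$, and by \eqref{E:hyperelliptic} and Lemma \ref{L:inherit} (3) so is $\Gamma_{1,2}$.

For the converse, the case $g=0$ is Proposition \ref{P:sphere}. The case $(g,n)=(2,0)$ follows from the same proposition, together with \eqref{E:hyperelliptic} and Lemma \ref{L:inherit} (3).

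In every remaining case, $g\geq1$ and $m=n+2g-2\geq3$. Cut along $g-1$ curves to obtain $\Sigma_{1,m}$. If $m>3$, cut further along a curve enclosing $m-2$ of the marked points and along a pants decomposition of its inside. The result is a collection $\cc$ whose complement consists of $\Sigma_{1,3}$ and copies of $\Sigma_{0,3}$. So $Z(A(\cc))/A(\cc)$ contains $P_{1,3}$ with finite index. If $\mcg$ were $\CAT(0)$, then by Lemma \ref{L:inherit} so would be $P_{1,3}$, contrary to Proposition \ref{P:torus}.
\end{proof}

\begin{Rem}
For $g\geq1$ the same proof gives the same classification for the pure groups $P_{g,n}$. In genus zero this is not so, since $P_{0,n}$ has finite index in $\Bbar_{n-1}$ and is therefore $\CAT(0)$ for $n\leq8$.
\end{Rem}


\section{Proofs of Theorems \ref{T:extension} and \ref{T:artin}} \label{S:consequences}

\begin{proof}[Proof of Theorem \ref{T:extension}]
The group $\Bbar_4$ is $\CAT(0)$ and has index five in $\Gamma_{0,5}$, which is not $\CAT(0)$.

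For the torsion free example, recall that every finite group is the holonomy group of a closed flat manifold \cite{AK}. So there is a torsion free group $\Lambda$ with a normal subgroup $L\cong\ZBbb^k$ such that $\Lambda/L$ is the symmetric group $S_5$. The action on the marked points gives a surjection $\Gamma_{0,5}\to S_5$. Let $G\subset\Gamma_{0,5}\times\Lambda$ consist of the pairs with the same image in $S_5$.

If $(\gamma,\lambda)\in G$ has finite order, then $\lambda=1$. Hence $\gamma\in P_{0,5}$, and so $\gamma=1$. Thus $G$ is torsion free. It contains the $\CAT(0)$ group $P_{0,5}\times L$ with finite index. The subgroup $1\times L$ is normal in $G$, with quotient $\Gamma_{0,5}$. By Lemma \ref{L:inherit} (1), $G$ is not $\CAT(0)$.
\end{proof}

For Theorem \ref{T:artin} we need two known results. Let ${\mathcal A}_S$ be a spherical Artin group with connected Coxeter graph and standard generating set $S$. For $U\subset S$, the subgroup ${\mathcal A}_U$ generated by $U$ is the Artin group of the corresponding subgraph. Let $\Delta_U$ be its Garside element. Conjugation by $\Delta_U$ permutes $U$, and $\Delta_U^2$ is central in ${\mathcal A}_U$.

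The first result is that the Artin group of type $D_4$ has infinite cyclic center, and that the quotient by the center is isomorphic to $P_{1,3}$ (see \cite{LP,S}).

The second is the description of centralizers due to Paris \cite[\S5]{P} (see also \cite{G}). We need it only when $U$ is connected and $S\setminus U$ is a single generator. In that case it states that every element commuting with $\Delta_U^2$ is the product of an element of ${\mathcal A}_U$ and a ribbon. Here a ribbon is a product of elements $(\Delta_V^{-1}\Delta_S)^{\pm1}$, each of which conjugates the subset of $S$ reached so far, starting from $U$, to the next one. The only subsets that occur are $U$ and $\Delta_S^{-1}U\Delta_S$. Moving the factors $\Delta_V$ to the left, we obtain
\begin{equation} \label{E:paris}
Z(\Delta_U^2)\subset{\mathcal A}_U\cdot\langle\Delta_S\rangle\ .
\end{equation}

\begin{Lem} \label{L:parabolic}
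Let $U\subset S$ be connected, with $S\setminus U$ a single generator. If ${\mathcal A}_S$ is $\CAT(0)$, then so is ${\mathcal A}_U$.
\end{Lem}

\begin{proof}
By Lemma \ref{L:cocompact}, $Z(\Delta_U^2)$ acts geometrically on $\Min(\Delta_U^2)$. By \eqref{E:paris}, the subgroup generated by ${\mathcal A}_U$ and $\Delta_S^2$ has index at most two in it, so this subgroup is $\CAT(0)$. No nonzero power of $\Delta_S$ lies in ${\mathcal A}_U$, and so the subgroup is ${\mathcal A}_U\times\langle\Delta_S^2\rangle$. Now apply Lemma \ref{L:inherit} (1) to the second factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:artin}]
If the Artin group of type $D_4$ were $\CAT(0)$, then by Lemma \ref{L:inherit} (1) so would be its central quotient $P_{1,3}$. This contradicts Proposition \ref{P:torus}. The other cases follow by applying Lemma \ref{L:parabolic} along the chains of Coxeter graphs
$$
D_4\subset D_5\subset\cdots\subset D_n\ ,\qquad D_4\subset D_5\subset E_6\subset E_7\subset E_8\ .\qedhere
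$$
\end{proof}


\section{Further Results} \label{S:further}

For the braid groups, the method gives rigidity in place of a contradiction. By Lemma \ref{L:inherit}, every geometric action of $B_n$ induces one of $\Bbar_n$. We say that a curve encloses the marked points on the side away from $\infty$.

\begin{Thm} \label{T:braid}
Suppose $\Bbar_n$, $n\geq4$, acts geometrically on a $\CAT(0)$ space. There is a constant $\lambda>0$ with the following property. If $c$ and $c'$ are disjoint or equal curves enclosing $i$ and $j$ points, with $i\leq j$, then
$$
\langle T_c,T_{c'}\rangle=
\begin{cases}
\lambda\, i(i-1)\,j(n-j) & \text{if $c$ is equal to or lies inside $c'$,}\\
-\lambda\, i(i-1)\,j(j-1) & \text{otherwise.}
\end{cases}
$$
\end{Thm}

\begin{proof}
Let $h=\langle T_2,\cdot\,\rangle$. Write the full twist on $j-1$ strands as the product of the standard generators of the pure braid group, and replace the first strand by the disk bounded by $c_{12}$. This gives the generalized lantern relation, which expresses $T_jT_2^{\,j-3}$ as a product of twists about two kinds of curves. There are $j-2$ curves enclosing $c_{12}$ and one other point, and $\binom{j-2}{2}$ curves outside $c_{12}$ enclosing two other points. In $Z(T_2)$, twists of the first kind are conjugate to $T_3$, and those of the second kind are conjugate to $\sigma_3^2$. With \eqref{E:alpha}, this yields
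$$
2\alpha_j=h(T_j)=(3-j)\,h(T_2)+(j-2)\,h(T_3)+\binom{j-2}{2}h(\sigma_3^2)\ ,\qquad 2\leq j\leq n\ .
$$
So $\alpha_j=Q(j)$ for a polynomial $Q$ of degree at most two, in which the coefficient of $j^2$ is $h(\sigma_3^2)/4$.

We have $Q(n)=0$ because $T_n=1$, and $Q(0)=0$ by \eqref{E:linear} and \eqref{E:quadratic}. Hence $Q(j)=\lambda j(n-j)$ and $h(\sigma_3^2)=-4\lambda$. Since $2Q(2)=|T_2|^2$, the constant $\lambda$ is positive. The first case of the theorem is now \eqref{E:alpha}, after conjugating. In the second case, we apply \eqref{E:fulltwist} inside each of the two curves and find
$$
\langle T_c,T_{c'}\rangle=\binom i2\binom j2\langle T_2,\sigma_3^2\rangle=-\lambda\, i(i-1)\,j(j-1)\ .\qedhere
$$
\end{proof}

\noindent For $n\leq7$ these values are realized by the complexes of Brady and McCammond \cite{BM,HKS,J}. For larger $n$, the theorem prescribes the shape of every flat spanned by Dehn twists in any space that could show $B_n$ to be $\CAT(0)$.

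The braid groups of the sphere behave differently from those of the disk.

\begin{Cor}
The braid group of the sphere on $n\geq5$ strands is not $\CAT(0)$. Neither is the hyperelliptic mapping class group of a closed surface of genus $g\geq2$.
\end{Cor}

\begin{proof}
These groups are central extensions by $\ZBbb/2$ of $\Gamma_{0,n}$ and $\Gamma_{0,2g+2}$, respectively \cite{FM}. Apply Proposition \ref{P:sphere} and Lemma \ref{L:inherit} (3).
\end{proof}

Our arguments leave two questions open. They do not decide whether the Artin groups of types $F_4$ and $H_4$ are $\CAT(0)$. Also, the proof of Proposition \ref{P:torus} uses torsion and the conjugacy of Dehn twists, so it does not decide whether $P_{1,3}$ has a $\CAT(0)$ subgroup of finite index. By Theorem \ref{T:extension}, the latter is a separate problem.

\end{document}
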